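# Crack growth by vanishing viscosity in a random medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a plane crack of arbitrary shape, opening in mode I in a three-dimensional elastic body whose toughness is raised by a Poisson field of small inclusions. The crack grows by a viscous incremental scheme. We prove that, as the viscosity, the time step and the size of the inclusions vanish, the evolution converges almost surely to one that obeys Griffith's criterion with a deterministic effective toughness. The front is not linearized, and no relation between the viscosity and the size of the inclusions is needed. In general the effective toughness is neither the mean nor the maximum of the local one.

**Keywords:** brittle fracture; vanishing viscosity; Griffith's criterion; effective toughness; stochastic homogenization; depinning.

## Introduction

The toughness in Griffith's criterion is measured on specimens much larger than the particles of which a material is made. It is therefore natural to ask whether the criterion is stable under a change of scale, and with which toughness.

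The answer depends on the notion of equilibrium. For global minimizers [15], homogenization is understood [18], and a crack confined to a plane sees only the mean toughness. The vanishing viscosity method [21, 22, 23] was developed to follow locally stable states instead. Almi, Lazzaroni and Lucardesi [1] carried it out in planar elasticity, for cracks of bounded curvature and a toughness depending on the position. In a heterogeneous body the two notions differ on the macroscopic scale. In two dimensions, a tip moving on a given path has to pass every peak of the toughness, so it sees the maximum. Other toughening mechanisms are explored numerically in [19].

In three dimensions a front can bend around an obstacle, and each part of it loads all the others. Since Gao and Rice [17], the resulting effective toughness has been studied by simulations and scaling arguments, mostly for the equation linearized around a straight front [7, 24, 26]. Its existence in a random medium has not, to our knowledge, been proved.

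For interface models, pinning at small forces is proved in [8, 10]. Whether a single threshold separates pinning from motion at positive speed is a delicate question [4], and the answer can be negative in correlated media [9]. Fischer and Ingmanns [13, 14] homogenize forced curvature flows that have an effective minimum speed, and give a criterion for it. For the Bernoulli problem, a local relative of ours, the periodic case is treated in [6, 12, 20]. There the threshold can be a discontinuous function of the direction.

In this paper we construct the effective toughness of a Poisson medium (Theorem 1.3). We prove that it governs the limit of the viscous evolutions (Theorem 1.4), for fronts with no constraint on curvature or topology. The crack is confined to a plane and loaded in mode I, so we do not address the selection of a non-planar path.

The proof has two halves. Below the threshold we must build stable fronts of any shape from nearly straight ones. Intersecting cracks only produces convex corners, and the difficulty is to bend a front the other way. We do so by a Möbius map, which respects the equations and changes a Poisson medium very little. Above the threshold we show that a slow front is slow at many well separated places on a smaller scale. This gives a speed bounded from below on all scales.

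Several tools come from elsewhere. The use of the sharp threshold theorems [16, 28] on a torus follows [5]. Conformal transport of Poisson points appears in [3]. Local barriers are glued in [8, 12], and cascades of rare events are as in [27].

### Notation

We set $\Pi=\{x_3=0\}\subset\mathbb R^3$. The open ball is $B_r(y)$, and $D_r(y)=B_r(y)\cap\Pi$. Functions on $\mathbb R^3$ are even in $x_3$. We write $Z(w)=\{x\in\Pi:w(x)=0\}$ and $w_{y,r}(x)=r^{-1/2}w(y+rx)$. For a unit vector $n\in\Pi$,
$$U_n(x)=\operatorname{Re}\sqrt{x\cdot n+i|x_3|},\qquad U=U_{e_1}.$$
We also write $U(x_1,x_3)$ for $U(x)$. A number is *dyadic* if it is a power of $2$. The constants $c,C>0$ may change from line to line.

## 1. Description of the model and main results

### 1.1. Stable cracks

The body fills $\mathbb R^3$ and is homogeneous, isotropic and linearly elastic. A *crack* is a bounded open set $A\subset\Pi$ that contains the initial crack $A_0$. At time $t$ its faces carry the pressure $tp$. We assume:

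- **(H1)** $\overline{A_0}\subset sA_0$ for every $s>1$;
- **(H2)** $p\in C_c(A_0)$, $p\ge0$, $p\not\equiv0$.

Under a pressure $q$, the normal displacement of the upper face solves, in suitable units, $(-\Delta)^{1/2}u=q$ in $A$ and $u=0$ in $\Pi\setminus A$; see e.g. [25]. We work with its harmonic extension $u_A[q]$. This is the Green potential of $2q\,\mathcal H^2|_\Pi$ in $\mathbb R^3\setminus(\Pi\setminus A)$, extended by zero. It increases with $A$ and $q$, and is bounded by the Newtonian potential.

**Definition 1.1.** Let $w\ge0$. A pair $(y,n)$ is a *front point* of $w$ if $y\in Z(w)$ and $w>0$ on some disc $D_r(y+rn)$. The *stress intensity factor* there is
$$K(w;y,n)=\sup\{\beta\ge0:\ w(x)\ge\beta U_n(x-y)-o(|x-y|^{1/2})\text{ as }x\to y\}.$$
Given a positive continuous function $k(y,n)$, a crack $A$ is *$k$-stable* under $q$ if $K(u_A[q];y,n)\le k(y,n)$ at all front points.

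A function $w\ge0$ is *admissible* in an open set $O$ if it is continuous in $O$ and superharmonic in $O\setminus Z(w)$. The class $\mathcal S(k,O)$ consists of the admissible functions with $K\le k$ at all front points.

We normalize so that the energy release rate is $\mathcal G=K^2$ and the toughness is $\kappa=k^2$. Note that $K$ is unchanged by the rescaling $w\mapsto w_{y,r}$.

**Proposition 1.2.** *Assume (H2) and $\inf k>0$. There is a least crack $A$ that is $k$-stable under $p$. If $y\in\partial A\setminus\overline{A_0}$ and some disc $D_r(y-rn)$ does not meet $A$, then $u_A[p]=\beta U_n(\cdot-y)+o(|\cdot-y|^{1/2})$ with $\beta\ge k(y,n)$.*

### 1.2. The medium and the incremental scheme

Fix $0<k_0<k_1$ and $\Lambda>0$. Let $\mathcal I$ be the compact set of $\Lambda$-Lipschitz functions $\psi:\Pi\to[0,k_1-k_0]$ that vanish outside $D_1$. Let $m$ be a finite Borel measure on $\mathcal I$.

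- **(H3)** $k(x)=k_0+\max\big(\{0\}\cup\{\psi(x-z):(z,\psi)\in\mathcal X\}\big)$, where $\mathcal X$ is a Poisson process on $\Pi\times\mathcal I$ with intensity $dz\otimes m$.

Thus the inclusions may have random shape, orientation and strength.

Let $\varepsilon>0$ be their size, $\mu\ge0$ the viscosity and $\tau>0$ the time step. For $i\ge1$, let $A_i$ be the least crack containing $A_{i-1}$ that is stable under $i\tau p$ for the function
$$\big(k(x/\varepsilon)^2+\mu V_i(x)\big)^{1/2},\qquad V_i(x)=\operatorname{dist}(x,A_{i-1})/\tau .$$
As in [2], $V_i$ is the discrete normal velocity. By Proposition 1.2 this is an implicit scheme for the viscous Griffith law:

- **(G1)** $A_{i-1}\subset A_i$;
- **(G2)** $\mathcal G\le\kappa+\mu V_i$ on the front;
- **(G3)** $\mathcal G\ge\kappa+\mu V_i$ where the front has moved.

Here (G2) is tested with interior discs and (G3) with exterior ones. For $t\in[i\tau,(i+1)\tau)$ we set $A^{\varepsilon,\mu,\tau}(t)=A_i$ and $u^{\varepsilon,\mu,\tau}(t)=u_{A_i}[i\tau p]$.

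### 1.3. Main results

Let $\mathcal F(\alpha,n,\eta,L)$ be the event
$$\text{there is } w\in\mathcal S(k(L\,\cdot),B_1)\text{ with }|w-\alpha U_n|\le\eta\text{ in }B_1 .$$
It says that the medium can hold a nearly straight front of length $L$ under the remote stress intensity factor $\alpha$.

**Theorem 1.3 (Effective toughness).** *Assume (H3). There is a Lipschitz function $k^*:S^1\to[k_0,k_1]$ with the following properties.*

*(a) If $\alpha<k^*(n)$, then for every $\eta>0$ we have $\mathbb P(\mathcal F(\alpha,n,\eta,L))\ge1-1/L$ for large $L$.*

*(b) If $\alpha>k^*(n)$, then for every $Q$ there is $\eta>0$ with $\mathbb P(\mathcal F(\alpha,n,\eta,L))\le L^{-Q}$ for large $L$.*

Let $A^*(t)$ be the least $k^*$-stable crack under $tp$, and let $u^*(t)$ be its displacement. By Proposition 1.2, this evolution obeys Griffith's criterion with toughness $k^*(n)^2$.

**Theorem 1.4 (Homogenization).** *Assume (H1)–(H3). There is a deterministic countable set of times outside of which the following holds, almost surely and for all $t>0$ at once. As $\varepsilon\to0$, $\mu\to0$ and $\tau/\varepsilon\to0$,*
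$$u^{\varepsilon,\mu,\tau}(t)\to u^*(t)\ \text{ uniformly},\qquad \overline{A^{\varepsilon,\mu,\tau}(t)}\to\overline{A^*(t)}\ \text{ in the Hausdorff metric}.$$

The last result shows that $k^*$ can be far from both the maximum and the mean of $k$.

**Proposition 1.5.** *Fix $k_0,k_1$ and $\lambda>0$.*

*(a) If $m(\mathcal I)$ is small enough, then $k^*\le(1+\lambda)k_0$.*

*(b) There is an isotropic medium with $\mathbb P(k(0)>k_0)<\lambda$ and $k^*\ge(1-\lambda)k_1$.*

## 2. Preliminary results

The function $U$ is harmonic off $Z(U)$, nondecreasing in $x_1$, and $\frac12$-Hölder with constant $1$. It satisfies $U\ge c|x_3|$ in $B_2$, and $U\le|x_3||x_1|^{-1/2}$ where $x_1<0$.

**Lemma 2.1 (Gluing).** *Let $w$ be admissible in $O$. Let $B^j$ be finitely many balls centred on $\Pi$, and let $w_j\in\mathcal S(k,B^j)\cap C(\overline{B^j})$ satisfy $w_j\ge w$ on $O\cap\partial B^j$. Let $W$ be the minimum of $w$ and the $w_j$, each taken on its own ball. Assume either that $w\in\mathcal S(k,O)$, or that the sets $Z(w_j)\cap B^j$ cover the boundary of $Z(w)$ relative to $O\cap\Pi$. Then $W\in\mathcal S(k,O)$.*

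*Proof.* $W$ is admissible by the pasting lemma for superharmonic functions. At a front point of $W$, one of the competing functions vanishes and lies above $W$ nearby. The point is then a front point of that function, and its stress intensity factor is at least that of $W$. If the function is $w$, the point lies on the boundary of $Z(w)$. ∎

Let $S$ be a Möbius map commuting with the reflection in $\Pi$, with conformal factor $|DS|$. The Kelvin transform $w^S=|DS|^{1/2}\,w\circ S$ preserves admissibility and front points, and multiplies $K$ by $|DS|$. We shall use
$$S_\theta(x)=\frac{x+\theta|x|^2e_1}{H(x)},\qquad H(x)=|e_1+\theta x|^2,\qquad |DS_\theta|=\frac1H .$$
By homogeneity, $U^{S_\theta}=H^{-1}U(x+\theta|x|^2e_1)$. For $|\theta|\le1/100$ and $b\in D_1$, set
$$\Phi_{\theta,b}(x)=(1-3|\theta|)^2\,U^{S_\theta}(x-b),\qquad F(x)=x_1-b_1+\theta|x-b|^2 .$$
In $B_2$ this function is harmonic off its zero set, and
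$$(1-12|\theta|)\,U(F,x_3)\le\Phi_{\theta,b}\le U(F,x_3),\qquad 1-12|\theta|\le K(\Phi_{\theta,b})\le1. \tag{2.1}$$
Its front lies on the circle $\{F=0\}$, of radius $1/(2|\theta|)$, where $|\nabla F|=1$. If $\delta\le10^{-3}$, $\theta=10\delta$ and $|b-3\delta e_1|\le\delta$, then
$$F<0\ \text{ on }D_\delta,\qquad F\ge x_1+3\delta\ \text{ for }0.9\le|x|\le1.1. \tag{2.2}$$

We need the following form of Hopf's lemma. Let $f\ge0$ be superharmonic in $B_2\setminus Z(\Phi_{\theta,0})$, and let $f\ge1$ on a ball of radius $\rho$ contained in $B_{3/2}$. Then
$$f\ge c\rho^2\,\Phi_{\theta,0}\quad\text{in }B_{1/2}. \tag{2.3}$$
Indeed, comparison with the Green function of the upper half ball gives $f\ge c\rho^2$ on a fixed ball. A Kelvin transform reduces the claim to $\theta=0$. It then follows from the boundary Harnack inequality in the slit ball, by which positive even harmonic functions vanishing on the slit are locally comparable with $U$; see e.g. [11b].

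**Lemma 2.2.** *Given $0<\alpha'<\alpha$ and $\delta>0$, there is $\eta>0$ such that the following holds for $w$ admissible in $B_2$.*

*(a) If $w\ge\alpha U-\eta$, then $w\ge\alpha'U(\cdot-\delta e_1)$ in $\overline{B_1}$.*

*(b) If $w$ is harmonic off $\Pi$, $w\le\alpha'U+\eta$, and $w=0$ on $D_2\cap\{x_1\le-\delta/2\}$, then $w\le\alpha U(\cdot+\delta e_1)$ in $\overline{B_1}$.*

*Proof.* In each case let $f$ be the difference claimed to be nonnegative. For small $\eta$ we have $f\ge0$ on $D_2$. In the upper half ball, $f$ is superharmonic and $f\ge c(\alpha-\alpha')x_3-\eta$. Hence $f\ge c(\alpha-\alpha')x_3-\eta h$, where $h$ is the harmonic measure of the hemisphere. Since $h\le Cx_3$ in the upper half of $B_1$, the claim follows. ∎

For $\delta\le10^{-3}$ and $b\in[-\delta,5\delta]$, set $\phi_b=\Phi_{-4\delta,be_1}$ and $C_b=\overline{D_1}\setminus Z(\phi_b)$. These sets grow as $b$ decreases. Moreover $C_b\subset\{x_1>b\}$ and $C_{-\delta}\supset D_{\delta/2}$.

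**Lemma 2.3 (First contact).** *Let $w$ be admissible near $\overline{B_1}$, with $w\ge\alpha U(\cdot-\delta e_1)$ in $\overline{B_1}$. If $w>0$ on $C_b$, then $w\ge\alpha\phi_b$ in $B_1$, and every zero $y\in\overline{C_b}$ of $w$ gives a front point with*
$$|y|\le\tfrac34,\qquad|n-e_1|\le C\delta,\qquad K(w;y,n)\ge(1-C\delta)\alpha .$$
*If $w$ has a zero in $C_{-\delta}$, such a point exists for some $b$.*

*Proof.* On $\partial B_1$ we have $F\le x_1-2\delta$, so $\alpha\phi_b\le w$ there. The maximum principle in $B_1\setminus Z(\phi_b)$ gives the first claim. A zero $y\in\overline{C_b}$ has $y_1\le\delta$ and $F(y)=0$, whence $|y-be_1|^2\le1/2$. The other bounds follow from (2.1). For the last claim, take the least $b$ such that $w>0$ on $C_b$. ∎

**Lemma 2.4.** *(a) Let $w_j\in\mathcal S(k_j,O)$. If $w_j\to w$ and $(k_j-k)^+\to0$ locally uniformly, then $w\in\mathcal S(k,O)$.*

*(b) If $w\in\mathcal S(k,O)$ is harmonic off $Z(w)$, it is locally $\frac12$-Hölder, with bounds depending only on $\sup k$ and $\sup w$. The displacement of a stable crack $A$ is continuous, and obeys the same bounds near $\Pi\setminus A$.*

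*(c) Let $w$ be as in (b), and let $y$ lie on the relative boundary of $Z(w)$. If $w>0$ on $D_r(y+rn)$, or $w=0$ on $D_r(y-rn)$, then $w=\beta U_n(\cdot-y)+o(|\cdot-y|^{1/2})$ for some $\beta\ge0$.*

*Proof.* (a) Suppose $K(w;y,n)>\alpha>k(y,n)$. Choose $\delta$ small, rotate, and rescale by a small factor around $y$. By Lemma 2.2(a), $w_j\ge\alpha U(\cdot-\delta e_1)$ for large $j$. By Lemma 2.3 and stability, $w_j$ has no zero in $C_{-\delta}$. So $w_j\ge\alpha\phi_{-\delta}$, which contradicts $w(y)=0$.

(b) Let $x\in\Pi$ be at small distance $d$ from $Z(w)$, with nearest point $y$. Harnack's inequality in $B_d(x)$ and (2.3) give $K(w;y,n)\ge c\,w(x)d^{-1/2}$. Hence $w(x)\le C\sqrt d\,\sup k$. Interior gradient estimates give the Hölder bound on $\Pi$, and estimates for harmonic functions in a half ball extend it. The argument on $\Pi$ does not use continuity. It therefore applies to $u_A$, which is the Poisson integral of its restriction to $\Pi$.

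(c) This is [11a, Lemma 2.1]. ∎

*Proof of Proposition 1.2.* We use the following barrier principle. Let $W\in\mathcal S(k,\mathbb R^3)$ be positive on $A_0$ and satisfy $-\Delta W\ge2p\,\mathcal H^2|_\Pi$ off $Z(W)$. If $B=\Pi\setminus Z(W)$ is bounded, then $u_B[p]\le W$, so $B$ is stable. In particular the intersection of two stable cracks is stable.

A large disc $D_R$ is stable. Indeed $u_{D_R}\le C/R$ on $\partial B_{R/2}$. So, outside $B_{R/2}$, we have $u_{D_R}\le CR^{-3/2}U_n(\cdot-y)$ for each front point $(y,n)$.

The displacements of the stable cracks in $D_R$ are equicontinuous by Lemma 2.4(b), and they form a family directed downwards. Their infimum is thus a uniform limit of members of the family. By Lemma 2.4(a) and the barrier principle, it defines the least stable crack.

The expansion follows from Lemma 2.4(c). Suppose $\beta<\alpha<k(y,n)$, and take $n=e_1$ and $\delta$ small. By Lemma 2.2(b), (2.1) and (2.2), for small $r$ the rescaled displacement lies below $\alpha\Phi_{10\delta,3\delta e_1}$ on $\partial B_1$. Gluing the two gives a smaller stable crack, a contradiction. ∎

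Finally, if $q$ is supported in a fixed compact set $E$ with $\operatorname{spt}p\subset E\subset A_0$, then
$$|u_A[q]-u_A[p]|\le C\|q-p\|_\infty\,u_A[p], \tag{2.4}$$
with $C$ independent of $A$. On $E$ this holds because $u_A[p]\ge u_{A_0}[p]\ge c$. Elsewhere it follows by the maximum principle.

## 3. The effective toughness

The events below are projections of Borel sets, by Lemma 2.4(a). They are thus measurable for the completed probability. We write $\mathbb P_s$ for the law of the medium with intensity $s\,dz\otimes m$. Define
$$k^*(n)=\sup\Big\{\alpha:\ \limsup_{L\to\infty}L^{c}\,\mathbb P(\mathcal F(\alpha,n,\eta,L))>0\ \text{ for all }\eta,c>0\Big\}. \tag{3.1}$$
The property in braces is preserved when $\alpha$ is decreased, because $w$ may be multiplied by a constant less than $1$. For the same reason, an error $\zeta$ in $k$ costs only a factor $1+\zeta/k_0$ in $\alpha$. We have $k^*\ge k_0$ since $k_0U_n\in\mathcal S(k_0,B_1)$, and $k^*\le k_1$ by Lemma 2.4(a).

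**Lemma 3.1.** *If $\alpha<k^*(n)$, $s>1$ and $\eta>0$, then $\limsup_L\mathbb P_s(\mathcal F(\alpha,n,\eta,L))=1$.*

*Proof.* We first discretize. Fix a small $\zeta>0$. Up to a null set, split $\mathcal I$ into finitely many sets $\mathcal I_l$ of positive measure and diameter at most $\zeta$. Choose $\varrho>0$ and integers $N_l$ with
$$m(\mathcal I_l)\le N_l\varrho\le s^{1/2}m(\mathcal I_l).$$
Make a list in which one element of each $\mathcal I_l$ appears $N_l$ times. Let $k^\pi$ be the medium obtained by placing each listed inclusion at each site of $\zeta\mathbb Z^2$, independently with probability $\pi$. Set $\pi_0=1-e^{-\varrho\zeta^2}$ and $\pi_1=1-e^{-s^{1/2}\varrho\zeta^2}$.

Rounding the Poisson points gives couplings with $k\le k^{\pi_0}+C\zeta$ under $\mathbb P$, and $k^{\pi_1}\le k+C\zeta$ under $\mathbb P_s$. Since $\zeta$ is arbitrary, it suffices to pass from the property in (3.1) for $k^{\pi_0}$ to the conclusion for $k^{\pi_1}$, at the same $\alpha$.

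Make the discrete medium periodic, with period $M=\lceil10L/\zeta\rceil$ sites. This does not change its law in discs of radius $2L$. Let $E$ be the event that $\mathcal F(\alpha,n,\eta/4,L)$ holds around some site. It is increasing and invariant under $M^2$ translations.

Let $I_j$ be the probability that the $j$-th variable is pivotal for $E$, and let $f(\pi)$ be the probability of $E$. Russo's formula and Talagrand's inequality [28] give
$$f'=\sum_jI_j\ge c\,f(1-f)\log\frac1{\max_jI_j}\qquad\text{on }[\pi_0,\pi_1].$$
By symmetry, either $\max I_j\le1/M$ or $\sum I_j\ge M$. In both cases $\big(\log\frac f{1-f}\big)'\ge c\log M$. By (3.1), $f(\pi_0)\ge L^{-o(1)}$ along a sequence of scales. Along that sequence $f(\pi_1)\to1$.

Now divide the sites into a bounded number of groups of diameter at most $\eta'L$. By Harris' inequality, for one of these groups the probability that $\mathcal F$ holds around one of its sites tends to $1$. By translation we may assume that this group contains $0$. If $\alpha\sqrt{\eta'}\le\eta/4$ and $\eta'\le1/2$, restricting to $B_{1/2}$ and rescaling gives $\mathcal F(\alpha,n,\eta,L/2)$. ∎

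Gluing requires fronts that lag at the centre and lead at the sides. Let $\mathcal P(\alpha,n,\delta,L)$ be the event that there is $w\in\mathcal S(k(L\,\cdot),B_1)\cap C(\overline{B_1})$ with
$$w\ge\alpha U_n(\cdot+\delta n)\ \text{ on }\partial B_1,\qquad w=0\ \text{ on }D_\delta .$$
This event grows as $\alpha$ or $\delta$ decreases. It depends only on the Poisson points in $D_{L+1}$.

**Lemma 3.2 (Bending).** *For small $\theta>0$ and for $\alpha>0$ there are $\eta>0$ and $\delta\in(0,\theta)$ such that, for $|n-n'|\le\theta$ and $L\ge2$,*
$$\mathbb P\big(\mathcal P((1-C\theta)\alpha,n',\delta,L)\big)\ge\mathbb P_{1+\theta}\big(\mathcal F(\alpha,n,\eta,4L)\big).$$
*The constant $C$ depends only on $\Lambda/k_0$.*

*Proof.* Take $n=e_1$ and $\zeta=\theta/10$. On the event on the right there is $w\in\mathcal S(k(L\,\cdot),B_4)$ with $|w-\alpha U|\le2\eta$. For small $\eta$, Lemma 2.2(a) gives $w\ge(1-\theta)\alpha U(\cdot-\zeta e_1)$ in $B_2$.

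*Step 1: closing a disc.* Let $\Theta$ be one minus the equilibrium potential of $\overline{D_{1/2}}$. It is $\frac12$-Hölder, so $c\Theta\in\mathcal S(k_0,\mathbb R^3)$ for some $c>0$. On $B_\rho(-\zeta e_1)$ we have $w\le2\eta+C\alpha\rho\zeta^{-1/2}$. Choose first $\rho$ and then $\eta$ small. Then $w$ lies below $c\sqrt\rho\,\Theta((\cdot+\zeta e_1)/\rho)$ on the boundary of this ball. Glue the two functions and translate by $\zeta e_1$, which does not change the law of the medium. We may now assume
$$w=0\ \text{ on }D_{\rho/2},\qquad w\ge(1-\theta)\alpha U(\cdot-2\zeta e_1)\ \text{ in }B_{3/2}\setminus B_{1/2}.$$

*Step 2: bending the front.* Let $R$ be the rotation about the $x_3$-axis with $Rn'=e_1$. Put $c_\theta=(1-2\theta)^3$ and $S=c_\theta S_\theta\circ R$. In $B_2$ we have $|DS|\le1-2\theta$, and the differential of $S$ is within $C\theta$ of the identity. Hence $w^S\in\mathcal S(k(LS(\cdot)),B_1)$ and $w^S=0$ on $D_{\rho/2}$. For $|x|=1$, with $H=H(Rx)$,
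$$w^S(x)\ge(1-\theta)\alpha\,\frac{c_\theta}H\,U\Big(Rx+\Big(\theta-\frac{2\zeta H}{c_\theta}\Big)e_1\Big)\ge(1-C\theta)\alpha\,U_{n'}\Big(x+\frac\theta2n'\Big).$$

*Step 3: transporting the medium.* Let $T(z)=LS(z/L)$ on $D_{2L}$. Replace each Poisson point $(T(z),\psi)$ by $(z,\psi)$. The new points form a Poisson process with intensity $(1+\theta)|DT|^2\,dz\otimes m\le dz\otimes m$. Complete it with independent points to a process of intensity $dz\otimes m$, and let $k'$ be the resulting medium.

Let $x\in D_L$. Every point within distance $1$ of $T(x)$ has the form $T(z)$ with $|z-x|\le2$, and then $|T(x)-T(z)-(x-z)|\le C\theta$. So $k\circ T\le k'+C\Lambda\theta$ on $D_L$. Therefore $(1-C\theta)w^S$ realizes the event on the left in the medium $k'$, with $\delta=\min\{\rho,\theta\}/2$. ∎

**Proposition 3.3 (Criterion for pinning).** *There is a universal $\delta_0>0$ with the following property. Suppose that $\mathbb P(\mathcal P(\alpha,n,\delta,L))\ge1-\delta^5$ for some $\delta\le\delta_0$ and $L\ge1$. Then, for every $\eta>0$ and all large $L'$,*
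$$\mathbb P\big(\mathcal F((1-2\delta)\alpha,n,\eta,L')\big)\ge1-1/L'.$$

*Proof.* Take $n=e_1$, and let $q(\alpha,\delta,L)$ be the probability that $\mathcal P$ fails. Set $\delta'=\delta/100$ and $\alpha'=(1-120\delta')\alpha$. We claim that, for every $L>0$ and $L'\ge4\max\{L,1\}/\delta'$,
$$q(\alpha',\delta',L')\le\Big(\frac{CL'}{\delta L}\,q(\alpha,\delta,L)\Big)^2. \tag{3.2}$$

Work in units of $L'$ and put $\ell=L/L'$. Let $\Psi=\alpha\Phi_{10\delta',b}$ with $b=2\delta'e_1$ or $b=4\delta'e_1$. Cover the arc $\{F=0\}\cap\overline{D_1}$ by at most $C/(\delta\ell)$ discs $D_{\delta\ell}(y)$ centred on it. Suppose that $\mathcal P(\alpha,e_1,\delta,L)$ holds around each centre $y$, with a function $w_y$ on $\overline{B_\ell(y)}$.

On this ball $F(x)\le x_1-y_1+\delta\ell$, so $w_y\ge\Psi$ on its boundary. By Lemma 2.1, the minimum $W$ of $\Psi$ and the $w_y$ belongs to $\mathcal S(k(L'\cdot),B_1)$. By (2.2) it vanishes on $D_{\delta'}$.

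It remains to compare $W$ with $g=\alpha'U(\cdot+\delta'e_1)$ on $\partial B_1$. By (2.1) and (2.2), $\Psi\ge g$ in the annulus $0.9\le|x|\le1.1$. A ball $B_\ell(y)$ that meets $\partial B_1$ lies in this annulus. On $D_\ell(y)$ we then have $x_1\le F-3\delta'\le-\delta'$, so $g=0$ there. The maximum principle in the half ball gives $w_y\ge g$. Thus $W$ realizes $\mathcal P(\alpha',e_1,\delta',L')$.

The two choices of $b$ give arcs at distance more than $\delta'$. Each attempt depends only on the Poisson points within $\ell+1/L'\le\delta'/2$ of its arc. The two attempts are therefore independent, and (3.2) follows.

Now iterate, with $\delta_j=100^{-j}\delta$, $L_0=L$ and $L_{j+1}=4L_j/\delta_{j+1}$. The slopes stay above $(1-2\delta)\alpha$. The failure probabilities satisfy $q_{j+1}\le(C\delta_j^{-2}q_j)^2$. For a suitable $C'$, the numbers $x_j=C'\delta_j^{-4}q_j$ thus satisfy $x_{j+1}\le x_j^2$. If $\delta_0$ is small, then $x_0\le1/2$ and $q_j\le2^{-2^j}$.

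Given $L'\in[L_{j+1},L_{j+2}]$, repeat the construction with $\Psi=(1-2\delta)\alpha U$ and pieces of size $L_j$. It fails with probability at most $C\delta_j^{-3}q_j$. This is less than $1/L'$ for large $j$, because $\log L_j=O(j^2)$. When it succeeds, $0\le\Psi-W\le\alpha(L_j/L')^{1/2}$, which tends to $0$. ∎

*Proof of Theorem 1.3.* Let $\alpha<k^*(n)$ and $|n'-n|\le\theta$, with $\theta$ small. Take $\eta$ and $\delta\le\delta_0$ from Lemma 3.2. By Lemma 3.1 there is $L\ge2$ for which
$$\mathbb P\big(\mathcal P((1-C\theta)\alpha,n',\delta,L)\big)\ge1-\delta^5 .$$
Proposition 3.3 then gives the bound in (a) for the slope $(1-C\theta)\alpha$ and the direction $n'$. Taking $n'=n$ and $\theta\to0$ proves (a). It also follows that $k^*(n')\ge(1-C\theta)k^*(n)$, so $k^*$ is Lipschitz.

If $\alpha>k^*(n)$, then (3.1) gives $\eta,c>0$ with $\mathbb P(\mathcal F(\alpha,n,\eta,L))\le L^{-c}$ for large $L$. The event $\mathcal F(\alpha,n,\eta/\sqrt{4M},L)$ implies $\mathcal F(\alpha,n,\eta,L/4M)$ around $M$ points spaced $L/M$ apart along the front. These events are independent for large $L$. Choosing $M>Q/c$ proves (b). ∎

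One more application of Lemma 3.2, together with $\mathbb P_{1+\theta}(\mathcal F)\ge\mathbb P(\mathcal F)$, gives the following.

**Corollary 3.4.** *If $\alpha<k^*(n)$, there is $\delta>0$ such that $\mathbb P(\mathcal P(\alpha,n,\delta,L))\ge1-1/L$ for large $L$.*

## 4. Propagation above the threshold

In this section lengths are measured in units of $\varepsilon$, and steps are counted backwards in time.

For $\sigma\ge1$, a *$\sigma$-chain* in $O$ is a finite sequence $w_0\ge w_1\ge\dots$ of admissible functions such that, except for the last one,
$$w_j\in\mathcal S\big((k^2+\sigma d_{j+1})^{1/2},O\big).$$
Here $d_j$ is the distance from $(O\cap\Pi)\setminus Z(w_j)$. The restriction of a chain to a smaller set is again a chain.

The chain is *$(\alpha,\delta,v,L)$-slow at $(y,n)$* if $B_L(y)\subset O$, $w_0(y)=0$, and, for all $0\le j\le\sigma L/(10v)$, the function $w_j$ is defined and
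$$w_j(x)\ge\alpha U_n\big(x-y-(\delta L+jv/\sigma)n\big)\quad\text{in }B_L(y).$$
Thus the front has been loaded at level $\alpha$, yet has reached $y$ with a mean speed of at most about $v$. The property is preserved when $\alpha$ decreases, or when $\delta$ or $v$ increases.

**Lemma 4.1.** *Let a chain be $(\alpha,\delta,v,L)$-slow at $(y,n)$, where $\alpha\ge k_0/2$, $v\le2$, $L\ge20$, and $\delta$ is small in terms of $k_0,k_1$. Set $\alpha'=(1-C\delta)\alpha$ and $v'=(1+C\delta)v$. Then some $w_i$ has a front point $(y',n')$, with $|y'-y|\le L/2$ and $|n'-n|\le C\delta$, such that:*

*(a) $\alpha'^2\le K(w_i;y',n')^2\le k(y')^2+v'$;*

*(b) for $L'\le L/100$, the chain $(w_{i+j})_j$ is $(\alpha',C\delta L'/L,v',L')$-slow at $(y',n')$;*

*(c) for $R\le L/100$ there is $y''$ with $r=|y''-y'|\in[Re^{-\delta^{-3}},R]$ such that this chain is $(\alpha',C\delta,v',L')$-slow at $(y'',n')$ for all $L'\in[r/20,r/10]$.*

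*Proof.* Take $y=0$ and $n=e_1$. Set $h=v/\sigma$ and $N=\lfloor L/(10h)\rfloor$. For $j\le N$, the functions $\tilde w_j=(w_j)_{jhe_1,L/2}$ lie above $\alpha U(\cdot-2\delta e_1)$ in $\overline{B_1}$.

We use the barriers of Lemma 2.3 with $2\delta$ in place of $\delta$. Let $b$ be the least number in $[-2\delta,2\delta]$ such that $\tilde w_j>0$ on $C_{b+8\delta j/N}$ for all $j\le N$. Since $\tilde w_0(0)=0$, we have $b>-2\delta$. So there is contact for some index $i$. Contact requires $b+8\delta i/N\le2\delta$, hence $i\le N/2$.

Return to the original variables. Let $(y',n')$ be the contact point and $\phi$ the barrier that touches $w_i$. Put $h'=h+4\delta L/N\le v'/\sigma$. For $j\le N/2$,
$$w_{i+j}\ge\phi(\cdot-jh'e_1)\quad\text{in }B_{L/20}(y'). \tag{4.1}$$
Moreover $\alpha'U(F,x_3)\le\phi\le\alpha U(F,x_3)$, where now
$$F(x)=(x-y')\cdot n'-\frac{16\delta}L|x-y'|^2 .$$
By (4.1) with $j=1$ we have $d_{i+1}(y')\le h'$, which gives (a). Claim (b) follows from (4.1) and the formula for $F$.

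Claim (c) follows in the same way once we find a zero $y''$ of $w_i$, with $r$ in the stated range, within $4\delta r$ of the tangent line to the front of $\phi$ at $y'$. Suppose that there is none.

Let $2Re^{-\delta^{-3}}\le\rho\le R/2$, and assume that $w_i\ge\beta\phi$ in $B_{2\rho}(y')$ for some $\beta\ge1$. Let $x_\rho$ be a point of the front of $\phi$ at distance $\rho$ from $y'$. Then $w_i$ has no zero in $D_{\delta\rho}(x_\rho)$, so it is superharmonic in $B_{\delta\rho}(x_\rho)$. The mean value inequality gives $w_i\ge c\beta\alpha\sqrt{\delta\rho}$ in $B_{\delta\rho/2}(x_\rho)$.

Since $\phi$ is $\frac12$-Hölder and vanishes at $x_\rho$, it follows that $w_i-\beta\phi\ge c\beta\alpha\sqrt{\delta\rho}$ in $B_{c\delta\rho}(x_\rho)$. By (2.3),
$$w_i\ge(1+c\delta^{5/2})\beta\phi\quad\text{in }B_{\rho/2}(y').$$
Starting from $\beta=1$ and $\rho=R/2$, we can repeat this step $c\delta^{-3}$ times. For small $\delta$ the result contradicts the upper bound in (a). ∎

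Fix a Lipschitz function $a:S^1\to[k_0,\infty)$ and a number $v\in(0,1]$. Put $\delta_L=(\log L)^{-1/6}$. For dyadic $L$ and $z\in\mathbb Z^2$, let $\mathcal T(L,z)$ be the following event: for some $\sigma\ge1$, $y\in D_1(z)$ and $n$, there is a $\sigma$-chain that is
$$\big((1-\delta_L)a(n),\ \delta_L,\ (1+\delta_L)v,\ L\big)\text{-slow at }(y,n).$$
This event depends only on the Poisson points in $D_{L+2}(z)$. Let $q(L)$ be its probability.

**Proposition 4.2 (Criterion for propagation).** *There are $\gamma\in(0,1/4)$ and $L_*$, depending only on $k_0$, $k_1$ and the Lipschitz constant of $a$, with the following property. Put $Q=6/\gamma$. If $L_0\ge L_*$ and $q(L)\le L^{-Q}$ for all dyadic $L\in[L_0^\gamma,L_0]$, then the same bound holds for all larger dyadic $L$.*

*Proof.* If $L'\le L^{2\gamma}$, then $\delta_{L'}\ge(2\gamma)^{-1/6}\delta_L$. For small $\gamma$, the number $\delta_{L'}$ thus absorbs all the losses $C\delta_L$ in Lemma 4.1(c), including the one due to the change of direction.

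Let $M=\lceil2/\gamma\rceil$. On $\mathcal T(L,0)$, apply Lemma 4.1(c) with $R=L^{2\gamma}e^{-2l\sqrt{\log L}}$ for $l=1,\dots,M$. Note that $\delta_L^{-3}=\sqrt{\log L}$. For large $L$ we obtain $M$ events $\mathcal T(L_l,z_l)$, with dyadic $L_l\in[L^\gamma,L^{2\gamma}]$ and $|z_l|\le L$. The discs $D_{L_l+2}(z_l)$ are pairwise disjoint. Each pair $(L_l,z_l)$ can be chosen in at most $L^3$ ways. By independence and induction,
$$q(L)\le\big(L^3L^{-\gamma Q}\big)^M=L^{-3M}\le L^{-Q}. \qquad∎$$

**Proposition 4.3.** *Let $a=(1+\lambda)k^*$ with $\lambda\in(0,1)$. There is $v>0$ such that $q(L)\le L^{-Q}$ for all large dyadic $L$.*

*Proof. Step 1: static fronts.* Fix $\delta$ small in terms of $\lambda$. Let $\mathcal Q(L)$ be the event that, for some $n$, there is $w\in\mathcal S(k(L\,\cdot),B_2)$ with a zero in $\overline{D_{\delta/4}}$ and with
$$w\ge g:=(1+\lambda/2)k^*(n)\,U_n(\cdot-\delta n).$$
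We show that $\mathbb P(\mathcal Q(L))=O(L^{-Q-1})$.

Replace $w$ by the harmonic function in $B_{3/2}\setminus Z(w)$ with boundary values $g$. The new function lies between $g$ and $\min\{w,\max g\}$, and has the same zeros as $w$. So it is still stable. It belongs to the set $\mathcal C$ of functions in $\mathcal S(k_1,B_{3/2})$ that are harmonic off their zero set, are bounded by a fixed constant, have a zero in $\overline{D_{\delta/4}}$, and lie above $g$ for some $n$. By Lemma 2.4, this deterministic set is compact for locally uniform convergence.

By Lemmas 2.3 and 2.4(c), each $w\in\mathcal C$ has a front point $(y,n')$ with an expansion $\beta U_{n'}$, where $\beta>k^*(n')$. Take $\eta$ from Theorem 1.3(b) for $\beta$, $n'$ and the exponent $Q+1$. Choose $r$ such that $|w_{y,r}-\beta U_{n'}|<\eta$ on $\overline{B_1}$. This is an open condition on $w$, so finitely many such conditions cover $\mathcal C$. Hence $\mathcal Q(L)$ implies one of finitely many translates of events $\mathcal F(\beta,n',\eta,rL)$, and the bound follows.

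*Step 2: from slow to static.* Choose $L_0\ge L_*$ so large that $\mathbb P(\mathcal Q(L/4))\le L^{-Q}$ and $\delta_L\ll\delta$ for $L\ge L_0^\gamma$. We show that, for small $v$, $\mathcal T(L,0)$ implies $\mathcal Q(L/4)$ when $L\in[L_0^\gamma,L_0]$. Proposition 4.2 then concludes the proof.

Take a slow chain in $B_L(y)$. For $j\le J=\lfloor\sigma\delta_LL/(2v)\rfloor$,
$$w_j\ge(1-\delta_L)a(n)\,U_n(\cdot-y-2\delta_LLn).$$
Fix $\zeta\le1$, small in terms of $\lambda$ and the medium, and tile $\Pi$ by squares of diameter less than $\zeta$. The family of squares meeting $Z(w_j)$ increases with $j$, so it changes at most $C(L/\zeta)^2$ times. Hence it is the same for two indices $i<i'\le J$ with $i'-i\ge cJ(\zeta/L)^2$. Put $h=2\zeta/(i'-i)$, and define in $B_{L-2}(y)$
$$W(x)=\min\{w_j(x+z):\ i\le j\le i',\ z\in\Pi,\ |z|\le(i'-j)h\}.$$
This function is admissible, vanishes at $y$, and lies above $(1-\delta_L)a(n)U_n(\cdot-y-3\delta_LLn)$.

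Let $x$ be a front point of $W$. Let $j$ be the largest index for which $w_j(x+z)=0$ with an allowed $z$. If $j=i'$, then $x$ is within less than $\zeta$ of $Z(w_i)$. In that case $W$ vanishes near $x$ in $\Pi$, which is impossible. So $j<i'$, and $w_{j+1}>0$ on the closed disc of radius $(i'-j-1)h$ about $x$. It follows that $d_{j+1}(x+z)\le h$.

Since $W\le w_j(\cdot+z)$, at $x$ we have $K(W)^2\le k(x+z)^2+\sigma h$. Here $\sigma h\le CvL/(\zeta\delta_L)$, uniformly in $\sigma$. For small $v$ we conclude that $W/(1+\lambda/4)\in\mathcal S(k,B_{L-2}(y))$. After rescaling, this function realizes $\mathcal Q(L/4)$. ∎

## 5. Vanishing viscosity and homogenization

We abbreviate $A^{\varepsilon,\mu,\tau}$ and $u^{\varepsilon,\mu,\tau}$ to $A^\varepsilon$ and $u^\varepsilon$. "Eventually" refers to the limit in Theorem 1.4.

By induction on the steps, any crack that is $k(\cdot/\varepsilon)$-stable under $tp$ contains $A^\varepsilon(t)$. In particular, for fixed $t$ all the cracks $A^\varepsilon(t)$ lie in one disc.

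**Proposition 5.1.** *Let $t<t'$, and let $A\supset\overline{A_0}$ be $k^*$-stable under $t'p$. Almost surely, $A^\varepsilon(t)\subset A$ eventually.*

*Proof.* For small $\rho>0$, the set $\hat A=\{x\in\Pi:\operatorname{dist}(x,\Pi\setminus A)>\rho\}$ contains $\overline{A_0}$. Let $\hat u=u_{\hat A}[tp]$. For $y\in\partial\hat A$, choose $z\in\Pi\setminus A$ with $|z-y|=\rho$, and put $n=(y-z)/\rho$. Then $(z,n)$ is a front point of $u_A$, and $\hat u=0$ on $D_\rho(z)$.

Fix $t''\in(t,t')$. Since $\hat A+z-y\subset A$, estimate (2.4) gives, for small $\rho$,
$$\hat u(x)\le u_A[t''p](x+z-y).$$
Hence $\hat u$ is continuous. By Lemma 2.4(c) applied to $u_A$, we also have $\hat u\le\beta U_n(\cdot-y)+o(|\cdot-y|^{1/2})$ with $\beta<k^*(n)$.

Choose $\alpha\in(\beta,k^*(n))$, and take $\delta$ from Corollary 3.4. By Lemma 2.2(b) there is $r>0$ such that $B_{2r}(y)$ does not meet $\overline{A_0}$ and
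$$\hat u(x)\le\alpha U_n(x-y+\delta rn/8)\quad\text{in }B_{2r}(y).$$
Finitely many of the discs $D_{\delta r/4}(y)$ cover $\partial\hat A$.

For each of them, choose a dyadic $L$ with $\varepsilon L\in(r/2,r]$. Then choose $\xi\in\frac{\delta L}{10}\mathbb Z^2$ with $|\varepsilon\xi-y|\le\delta\varepsilon L/4$. For each $L$, only a bounded number of points $\xi$ can occur. By Corollary 3.4 and the Borel–Cantelli lemma, almost surely $\mathcal P(\alpha,n,\delta,L)$ holds around $\xi$ for all small $\varepsilon$.

This provides a $k(\cdot/\varepsilon)$-stable function on $B_{\varepsilon L}(\varepsilon\xi)$. It lies above $\hat u$ on the boundary of this ball, and it vanishes on $D_{\delta r/4}(y)$. Glue these functions to $\hat u$ by Lemma 2.1. The barrier principle yields a crack contained in $\hat A$ that is $k(\cdot/\varepsilon)$-stable under $tp$. ∎

**Proposition 5.2.** *Almost surely, for every $t>0$, every compact subset of $A^*(t)$ is eventually contained in $A^\varepsilon(t)$.*

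*Proof.* By Proposition 4.3 and the Borel–Cantelli lemma, the following holds almost surely for each rational $\lambda\in(0,1)$ and the corresponding $v$. For all large dyadic $L'$, no event $\mathcal T(L',z)$ with $|z|\le L'^3$ occurs.

Fix such a medium and a sequence of parameters. Let $A_*$ be the set of points having a neighbourhood in $\Pi$ that, for some $s<t$, is eventually contained in $A^\varepsilon(s)$. This set is a crack. It suffices to show that it is $k^*$-stable under $tp$, since it then contains $A^*(t)$.

Suppose that $K(u_{A_*}[tp];y,n)>\alpha:=(1+2\lambda)k^*(n)$ at a front point. Fix $\delta$ small in terms of $\lambda$. As $A'\Subset A_*$ exhausts $A_*$ and $s\uparrow t$, the functions $u_{A'}[sp]$ increase to $u_{A_*}[tp]$, locally uniformly off $\Pi\setminus A_*$. So Lemma 2.2(a) gives $r>0$ and $s<t$ such that, eventually,
$$u^\varepsilon(s)\ge\alpha U_n(\cdot-y-\delta rn)\quad\text{in }B_{2r}(y).$$

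Let $s'\in(s,t)$, and suppose that $u^\varepsilon(s')$ has a zero $y_1\in D_{\delta r}(y)$. In units of $\varepsilon$, the displacements read backwards from time $s'$ form a $\sigma$-chain, with $\sigma=\max\{1,\mu\varepsilon/\tau\}$. Put $L=r/\varepsilon$. A run of $\sigma L/(5v)$ steps lasts
$$\frac r{5v}\max\{\tau/\varepsilon,\mu\},$$
which is eventually less than $s'-s$. So the chain is $(\alpha,2\delta,v/2,L)$-slow at $(y_1/\varepsilon,n)$.

Apply Lemma 4.1(b) with a dyadic $L'$ comparable to $\sqrt L$. It shows that $\mathcal T(L',z)$ occurs for some $|z|\le C/\varepsilon\le L'^3$. This is eventually impossible. Hence $D_{\delta r}(y)\subset A^\varepsilon(s')$ eventually. Then $y\in A_*$, a contradiction. ∎

*Proof of Theorem 1.4.* The maps $t\mapsto u^*(t)$ and $t\mapsto A^*(t)$ are nondecreasing. The functions $u^*(t)$ are equicontinuous for bounded $t$, and decay uniformly at infinity. So, outside a countable set of times, $u^*$ is continuous in the uniform norm and $\overline{A^*}$ is continuous in the Hausdorff metric. Let $t$ be such a time.

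Take rational numbers $t<t_1<t_2<t_3$ and a rational $s>1$. By scaling, $sA^*(t_3)$ is $k^*$-stable under $s^{-1/2}t_3\,p(\cdot/s)$, with displacement $s^{1/2}u^*(t_3)(\cdot/s)$. By (2.4), it is also stable under $t_2p$ when $s$ is close to $1$. By (H1) it contains $\overline{A_0}$. Proposition 5.1 and (2.4) give, eventually,
$$A^\varepsilon(t)\subset A^\varepsilon(t_1)\subset sA^*(t_3),\qquad u^\varepsilon(t)\le s^{1/2}u^*(t_3)(\cdot/s).$$
Only countably many null sets are discarded here. Letting $s\downarrow1$ and $t_3\downarrow t$ gives the upper bounds.

Proposition 5.2 gives the lower bound for the cracks. It also gives $u^\varepsilon(t)\ge u_{A'}[(t-\tau)p]$ eventually, for every crack $A'$ that is the union of $A_0$ and an open set compactly contained in $A^*(t)$. By Dini's theorem, $u_{A'}[tp]\to u^*(t)$ uniformly as $A'$ exhausts $A^*(t)$. ∎

Hypothesis (H1) was used only to place $\overline{A_0}$ inside a stable crack. For a general $A_0$, the theorem still holds at the continuity times for which $\overline{A_0}\subset A^*(t)$.

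## 6. Dilute and thin inclusions

*Proof of Proposition 1.5.* (a) We may assume $\lambda<1$. Take $a\equiv(1+\lambda/2)k_0$, and $v$ small in terms of $\lambda$ and $k_0$. By Lemma 4.1(a), for large $L$ the event $\mathcal T(L,0)$ requires an inclusion to meet $D_{L+1}$. So $q(L)\le C\,m(\mathcal I)L^2$. The constants of Proposition 4.2 do not depend on $m$. If $m(\mathcal I)$ is small, that proposition therefore gives $q(L)\le L^{-Q}$ for all large dyadic $L$.

Suppose $k^*(n)>\alpha=(1+\lambda)k_0$. Fix $\delta$ small, and let $w$ realize $\mathcal F(\alpha,n,\eta,L)$ with $\eta\ll\sqrt\delta$. Then $w$ has a zero in $D_\delta$. Otherwise it would be superharmonic in $B_\delta$, and the mean value inequality would give $w(0)\ge c\alpha\sqrt\delta-\eta>\eta$.

By Lemma 2.2(a), for small $\eta$ the constant chain formed by the rescaled $w$ is $((1-\delta)\alpha,C\delta,v/2,L/4)$-slow at this zero. By Lemma 4.1(b), some event $\mathcal T(L',z)$ occurs with $L'$ comparable to $\sqrt L$ and $|z|\le L$. The probability of this is $O(L^{2-Q/2})$, which tends to $0$. This contradicts Theorem 1.3(a).

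(b) Let the inclusions be thin rings, with intensity $\varrho$ and profile
$$\psi(x)=(k_1-k_0)\Big(1-\frac{\big||x|-\frac12\big|}\zeta\Big)^+,\qquad\zeta<\tfrac12 .$$
Then $k=k_1$ on the circle of radius $\frac12$ about each Poisson point.

Fix $\delta$ small, and put $\theta=10\delta$ and $L=\theta$. In units of $L$, each such circle is the front of a translate of $\Phi_{\theta,0}$. Suppose that one of them is the front of $\Phi_{\theta,b}$ with $|b-3\delta e_1|\le\delta$. By (2.1) and (2.2), the function $k_1\Phi_{\theta,b}$ then realizes $\mathcal P((1-12\theta)k_1,e_1,\delta,L)$. This fails with probability at most $\exp(-\pi\varrho\delta^2\theta^2)$.

Apply (3.2) once to reach a scale larger than $1$, and then apply Proposition 3.3. If $\varrho$ is large in terms of $\delta$ alone, we obtain $k^*\ge(1-C\delta)k_1$, whatever the value of $\zeta$. On the other hand, $\mathbb P(k(0)>k_0)\le2\pi\varrho\zeta$. It remains to choose $\delta$, $\varrho$ and $\zeta$ in this order. ∎

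## References

1. S. Almi, G. Lazzaroni, I. Lucardesi, *Crack growth by vanishing viscosity in planar elasticity*, Math. Eng. 2 (2020), 141–173.
2. F. Almgren, J. E. Taylor, L. Wang, *Curvature-driven flows: a variational approach*, SIAM J. Control Optim. 31 (1993).
3. I. Benjamini, O. Schramm, *Conformal invariance of Voronoi percolation*, Comm. Math. Phys. 197 (1998).
4. T. Bodineau, A. Teixeira, *Interface motion in random media*, Comm. Math. Phys. 334 (2015).
5. B. Bollobás, O. Riordan, *The critical probability for random Voronoi percolation in the plane is 1/2*, Probab. Theory Related Fields 136 (2006).
6. L. Caffarelli, K. Lee, *Homogenization of oscillating free boundaries: the elliptic case*, Comm. Partial Differential Equations 32 (2007).
7. V. Démery, A. Rosso, L. Ponson, *From microstructural features to effective toughness in disordered brittle solids*, arXiv:1212.1551.
8. N. Dirr, P. W. Dondl, M. Scheutzow, *Pinning of interfaces in random media*, Interfaces Free Bound. 13 (2011), 411–421.
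9. P. W. Dondl, M. Scheutzow, *Ballistic and sub-ballistic motion of interfaces in a field of random obstacles*, Ann. Appl. Probab. 27 (2017).
10. P. W. Dondl, M. Scheutzow, S. Throm, *Pinning of interfaces in a random elastic medium and logarithmic lattice embeddings in percolation*, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).
11. D. De Silva, O. Savin: (a) *Regularity of Lipschitz free boundaries for the thin one-phase problem*, arXiv:1205.1755; (b) *Boundary Harnack estimates in slit domains and applications to thin free boundary problems*, Rev. Mat. Iberoam. 32 (2016), 891–912.
12. W. M. Feldman, *Limit shapes of local minimizers for the Alt–Caffarelli energy functional in inhomogeneous media*, arXiv:1810.05738.
13. J. Fischer, J. Ingmanns, *Quantitative homogenization of forced geometric motions through random fields of obstacles*, arXiv:2603.12179.
14. J. Fischer, J. Ingmanns, *A sufficient criterion for ballistic behavior of forced geometric motions in random environment*, arXiv:2611.32724.
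15. G. A. Francfort, J.-J. Marigo, *Revisiting brittle fracture as an energy minimization problem*, J. Mech. Phys. Solids 46 (1998), 1319–1342.
16. E. Friedgut, G. Kalai, *Every monotone graph property has a sharp threshold*, Proc. Amer. Math. Soc. 124 (1996).
17. H. Gao, J. R. Rice, *A first-order perturbation analysis of crack trapping by arrays of obstacles*, J. Appl. Mech. 56 (1989).
18. A. Giacomini, M. Ponsiglione, *A Γ-convergence approach to stability of unilateral minimality properties in fracture mechanics and applications*, Arch. Ration. Mech. Anal. 180 (2006).
19. M. Z. Hossain, C.-J. Hsueh, B. Bourdin, K. Bhattacharya, *Effective toughness of heterogeneous media*, J. Mech. Phys. Solids 71 (2014), 15–32.
20. I. C. Kim, *Homogenization of a model problem on contact angle dynamics*, Comm. Partial Differential Equations 33 (2008).
21. D. Knees, A. Mielke, C. Zanini, *On the inviscid limit of a model for crack propagation*, Math. Models Methods Appl. Sci. 18 (2008).
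22. G. Lazzaroni, R. Toader, *A model for crack propagation based on viscous approximation*, Math. Models Methods Appl. Sci. 21 (2011).
23. M. Negri, C. Ortner, *Quasi-static crack propagation by Griffith's criterion*, Math. Models Methods Appl. Sci. 18 (2008).
24. S. Patinet, D. Vandembroucq, S. Roux, *Quantitative prediction of effective toughness at random heterogeneous interfaces*, arXiv:1212.3861.
25. J. R. Rice, *First-order variation in elastic fields due to variation in location of a planar crack front*, J. Appl. Mech. 52 (1985).
26. S. Roux, D. Vandembroucq, F. Hild, *Effective toughness of heterogeneous brittle materials*, Eur. J. Mech. A/Solids 22 (2003), 743–749.
27. A.-S. Sznitman, *Vacant set of random interlacements and percolation*, Ann. of Math. 171 (2010).
28. M. Talagrand, *On Russo's approximate zero-one law*, Ann. Probab. 22 (1994).
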